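\documentclass[12pt,fleqn]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prob}[thm]{Problem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\er}{\mathbb R}
\newcommand{\zet}{\mathbb Z}
\newcommand{\con}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\sgn}{sgn}

\title{Prime Banach spaces $\mathcal C(K)$}
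\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct, in ZFC, a compact space $K$ such that every infinite-dimensional complemented subspace of $\C(K)$ is isomorphic to $\C(K)$, while $\C(K)$ is isomorphic neither to $c_0$ nor to $\ell_\infty$. In fact, there are $2^\con$ pairwise non-isomorphic spaces of this kind with $K$ separable and zero-dimensional. Consequently, the classical sequence spaces are not the only prime Banach lattices, nor the only prime Banach spaces isomorphic to their squares. Each of the examples is a Grothendieck space without copies of $\ell_\infty$, and its identity factors through every operator on it which is not weakly compact.
\end{abstract}

\maketitle

\section{Introduction}

An infinite-dimensional Banach space $X$ is \emph{prime} if each of its infinite-dimensional complemented subspaces is isomorphic to $X$. Pe\l czy\'nski \cite{Pe60} showed in 1960 that $c_0$ and $\ell_p$, $1\le p<\infty$, are prime, and Lindenstrauss \cite{Li67} added $\ell_\infty$ in 1967. Further examples were found thirty years later by Gowers and Maurey \cite{GM97}. Theirs are prime for a different reason: they are isomorphic to their subspaces of finite codimension and have no other infinite-dimensional complemented subspaces. To the best of our knowledge, no prime Banach lattice has been known apart from $c_0$ and the spaces $\ell_p$, and in particular no prime space $\C(K)$ apart from $c_0$ and $\ell_\infty=\C(\beta\omega)$.

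The complemented subspaces of $\C(K)$ have been classified for very few compact spaces $K$; see Johnson, Kania, and Schechtman \cite{JKS16}. Most general results provide many such subspaces. For instance, Cembranos \cite{Ce84} and Freniche \cite{Fr84} found a complemented copy of $c_0$ in $\C(K\times L)$ for all infinite $K$ and $L$. Plebanek, Rondo\v s, and Sobota \cite{PRS}, solving problems of Alspach and Galego \cite{AG11}, found there a complemented copy of $\C([0,1])$ as soon as neither factor is scattered (see also \cite{RS26}). Thus the primeness of $\C(\beta\omega)$ is lost completely on passing to $\C(\beta\omega\times\beta\omega)$.

A third prime space $\C(K)$ can contain neither a complemented copy of $c_0$ nor a copy of $\ell_\infty$. The first infinite-dimensional $\C(K)$ with these two properties is due to Haydon \cite{Ha81}. Koszmider \cite{Ko04} and Plebanek \cite{Pl04} went further and obtained indecomposable spaces $\C(K)$. These, however, are not isomorphic to their hyperplanes, so they are not prime. Our main result, proved in Section \ref{mainproof}, is that prime spaces $\C(K)$ nevertheless exist in abundance. No additional set-theoretic axioms are used.

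\begin{thm}\label{main}
There is a family of $2^\con$ separable zero-dimensional compact spaces $K$ without isolated points such that the Banach spaces $\C(K)$ are prime, pairwise non-isomorphic, and not isomorphic to $c_0$ or $\ell_\infty$.

Moreover, each of them is isomorphic to its square, and its identity operator factors through every operator $\C(K)\to\C(K)$ which is not weakly compact.
\end{thm}

The number $2^\con$ is the largest possible, since $\C(K)$ embeds into $\ell_\infty$ for separable $K$. Let us record some consequences.

\begin{cor}\label{lattices}
There are $2^\con$ pairwise non-isomorphic non-separable prime Banach lattices, each isomorphic to its square.
\end{cor}

The classical proofs of primeness rely on Pe\l czy\'nski's decomposition method, that is, on an isomorphism between $X$ and an infinite sum of copies of $X$. The new spaces admit no such isomorphism.

\begin{cor}\label{properties}
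Let $K$ be as in Theorem \ref{main}. Then:
\begin{enumerate}[(i)]
\item $\C(K)$ is a Grothendieck space containing no copy of $\ell_\infty$;
\item $\C(K)$ is not isomorphic to $c_0(E)$ or $\ell_p(E)$ for any Banach space $E$ and any $1\le p\le\infty$;
\item $\C(K\times K)$ has uncountably many pairwise non-isomorphic complemented subspaces.
\end{enumerate}
\end{cor}

\begin{proof}
The space $\C(K)$ is prime and is not isomorphic to $c_0$ or to any $\ell_p$, so none of these spaces is complemented in it. This gives (ii). It also gives (i), because $\ell_\infty$ is injective and a space $\C(K)$ without complemented copies of $c_0$ is Grothendieck \cite[Proposition 4.1.2]{GK21}. Since $K$ is not scattered, \cite[Corollary 1.3]{PRS} shows that $\C([0,1])$ is complemented in $\C(K\times K)$. Hence so is $\C([0,\alpha])$ for every $\alpha<\omega_1$, and (iii) follows.
\end{proof}

We now describe the proof and the origin of its ingredients. As in \cite{GM97}, we prescribe an algebra of operators and build a space which has essentially no other operators; see \cite{Ko12} for an earlier $\C(K)$ construction in this spirit. Unwanted operators are removed by adding suprema of disjoint sequences while keeping certain pairs of sets unseparated. This is the method of \cite{Ha81,Ko04,Pl04}. The need to control functions with few discontinuities is also familiar from that work and from Schlackow \cite{Sc08}.

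The prescribed operators come from a two-to-one map, and they generate a relative of the Cuntz algebra $\mathcal O_2$. By an argument of Cuntz \cite{Cu81}, its non-zero idempotents are all equivalent provided that its $K_0$-group vanishes; for $K$-theory as a tool in Banach spaces see \cite{GM97,La99}. We prove this vanishing by a cutting argument modelled on those of Putnam \cite{Pu89} and of Higson, Roe, and Yu \cite{HRY93}.

Two further devices make the space prime. First, each clopen set is repeated infinitely many times along its own branch of a tree. This replaces the decomposition method without creating an infinite sum of copies of the whole space. Second, countably many pairs of points are identified, in a pattern which the dynamics preserves up to a single pair. This makes $\C(K)$ isomorphic to its hyperplanes.

\section{Preliminaries}

Compact spaces are Hausdorff, and Banach spaces and algebras are real. We write $X\simeq Y$ for isomorphic Banach spaces and $\cL(X)$ for the algebra of bounded operators on $X$. The Stone space of a Boolean algebra $\fB$ is $\St(\fB)$, and members of $\fB$ are also regarded as clopen subsets of $\St(\fB)$. Functionals on $\C(K)$ are identified with Radon measures.

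Let $K$ be zero-dimensional and let $T$ be an operator from $\C(K)$ into a Banach space. Put
\[\beta(T)=\sup\ \limsup_{k}\|Tf_k\|,\]
where the supremum is over all sequences $(f_k)$ in the unit ball which are supported by pairwise disjoint clopen sets. Then $\beta$ is a seminorm, $\beta(T)\le\|T\|$, and $\beta(T)=0$ if and only if $T$ is weakly compact; see \cite[Chapter VI]{DU77}. By the Dunford--Pettis property, a weakly compact operator $W$ on a complemented subspace of $\C(K)$ has compact square. Hence $I+W$ is Fredholm, and weakly compact projections have finite rank.

We use Rosenthal's lemma \cite[Lemma I.4.1]{DU77} in the following form. If $(\mu_n)$ is a bounded sequence of measures, $(A_n)$ are disjoint Borel sets, and $\eps>0$, then there is an infinite $N\sub\omega$ such that $\sum_{m\in N\sm\{n\}}|\mu_n|(A_m)<\eps$ for all $n\in N$.

The \emph{Gleason space} $G$ of a compact space $Z$ is the Stone space of the algebra of regular open subsets of $Z$. It comes with a continuous surjection $\pi\colon G\to Z$ such that every non-empty open subset of $G$ contains the preimage of a non-empty open subset of $Z$. The space $G$ is extremally disconnected: closures of open sets are open, and disjoint open sets have disjoint closures. Every bounded continuous function on a dense subset of $G$ extends continuously to $G$, see \cite[6M]{GJ60}.

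We finally recall what is needed from the $K$-theory of real Banach algebras; see \cite{Ka78,Sch93,Wo66}. Idempotent matrices $e,f$ over a unital algebra $\A$ are \emph{equivalent}, $e\sim f$, if $e=ab$ and $f=ba$ for some matrices $a,b$. The group $K_0(\A)$ is the Grothendieck group of the semigroup of equivalence classes under $\oplus$. Thus $[e]=0$ means that $e\oplus1_k\sim1_k$ for some $k\ge1$. If $L$ is a zero-dimensional compact space, then $K_0(\C(L))$ is generated by the classes of characteristic functions of clopen sets.

\begin{lemma}\label{lifting}
Let $\cJ$ be a closed ideal of a unital Banach algebra $\cS$. Then the sequence $K_0(\cJ)\to K_0(\cS)\to K_0(\cS/\cJ)$ is exact.

Suppose that $\cJ$ is the closure of an increasing union of closed subalgebras, each isomorphic to a finite direct sum of matrix algebras $M_d(\C(L))$ with $L$ compact and zero-dimensional. Then the second map is onto.
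\end{lemma}

\begin{proof}
By the long exact sequence and Bott periodicity, the sequence continues exactly with $K_0(\cS/\cJ)\to K_7(\cJ)$. The functor $K_7$ commutes with finite direct sums and with closures of directed unions, and is unchanged on passing to matrices. Since $\C(L)$ is the closure of a directed union of algebras $\er^k$ and $K_7(\er)=\pi_6(O)=0$, we get $K_7(\cJ)=0$.
\end{proof}

For a unital Banach algebra $\A$ let $Q=\ell_\infty(\A)/c_0(\A)$. Given closed subalgebras $\cD_N\sub\A$, each with its own unit of norm one, let $Q(\cD_N)$ be the closed subalgebra of $Q$ formed by the classes of bounded sequences $(a_N)$ with $a_N\in\cD_N$ for all large $N$. By the usual perturbation arguments, an idempotent matrix over $Q(\cD_N)$ is represented by a bounded sequence of idempotent matrices over the algebras $\cD_N$. Likewise, equivalent idempotents over $Q$ have eventually equivalent coordinates. Taking the classes of the coordinates therefore gives the following.

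\begin{lemma}\label{evaluation}
There is a homomorphism
\[\ev\colon K_0(Q)\to\prod_NK_0(\A)\Big/\bigoplus_NK_0(\A)\]
which sends the class of a constant idempotent sequence $(e)$ to the constant sequence $([e])$. If the maps $K_0(\cD_N)\to K_0(\A)$ are zero for all large $N$, then $\ev$ vanishes on the image of $K_0(Q(\cD_N))$.\qed
\end{lemma}

\section{The proof of Theorem \ref{main}}\label{mainproof}

We first fix a compact space with a family of self-maps, and then choose suitable algebras of its clopen sets. Next we describe the operators on the resulting spaces $\C(K)$, and finally their projections.

\subsection{The ambient space.}

Let $Z=2^\omega\times\zet_2$, where $\zet_2$ is the compact group of $2$-adic integers. For a finite binary word $v$ define maps of $Z$ by
\[s_v(\xi,t)=(v\xi,\,t+|v|),\qquad \sigma(\xi_0\xi_1\xi_2\ldots,t)=(\xi_1\xi_2\ldots,\,t-1).\]
Let $\pi\colon G\to Z$ be the Gleason space of $Z$. The above maps lift to $G$, and we denote the lifts by the same symbols. Thus $s_v$ is a homeomorphism of $G$ onto a clopen set $[v]$, with inverse $\sigma^{|v|}|[v]$.

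Preimages under $\pi$ of clopen subsets of $Z$ will be called \emph{basic} sets. There are countably many of them, and every non-empty open subset of $G$ contains a non-empty one. For $x\in G$, let $t_N(x)\in\zet/2^N\zet$ be the second coordinate of $\pi(x)$ modulo $2^N$.

The maps $s_v\sigma^k$ form a countable monoid $\Gamma$. Images and preimages of basic sets under members of $\Gamma$ are basic. Put
\[\Gamma_n=\{s_v\sigma^n\colon |v|\le2n\},\qquad \Gamma_nx=\{\vf x\colon\vf\in\Gamma_n\}.\]
If $k\le n$ and $|v|-k\le n$, then $s_v\sigma^k$ coincides on each set $[u]$, $|u|=n$, with a member of $\Gamma_n$. This applies to any fixed $\vf\in\Gamma$ when $n$ is large, to members of $\Gamma_k$ with $k\le n$, and to compositions of members of $\Gamma_k$ and $\Gamma_l$ with $k+l\le n$. In particular, $\Gamma_nx\sub\Gamma_{n+1}x$.

For each $x\in G$ the points $\pi(\vf x)$, $\vf\in\Gamma_n$, are distinct. Indeed, the second coordinate of $\pi(s_v\sigma^nx)$ determines $|v|$, and then the first one determines $v$. Call a non-empty basic set $O$ \emph{$n$-small} if $O\sub[u]$ for some $u$ of length $n$ and the sets $\vf[O]$, $\vf\in\Gamma_n$, are pairwise disjoint. Every point has an $n$-small neighborhood, and every non-empty open set contains an $n$-small set.

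Let $c=(111\ldots,0)\in Z$. Take a regular open subset of $Z$ with boundary $\{c\}$ and let $V$ be the corresponding clopen subset of $G$. Then $\pi^{-1}(c)$ is the only fiber of $\pi$ meeting both $V$ and its complement. Fix $p\in V$ and $q\notin V$ in this fiber. Fix also a countable dense set $D\sub G$ which contains $p,q$ and is closed under the members of $\Gamma$.

Let $S$ be the set of words ending with $1$. For $f\in\C(G)$ define $\Delta f\in\ell_\infty(S)$ by
\[\Delta f(w)=f(s_wp)-f(s_wq).\]
The points $s_wc$, where $w$ runs over all words, are distinct. Hence $\Delta\chi_V=0$, and for $w\in S$ and $V_w=s_w[V]$ the vector $\Delta\chi_{V_w}$ is the $w$-th unit vector. For $w\in S$ and $i=0,1$ we have
\begin{equation}\label{jumps}
\Delta(f\circ s_i)(w)=\Delta f(iw),\qquad \Delta(f\circ\sigma)(iw)=\Delta f(w).
\end{equation}
The one-letter word $1$ is the only member of $S$ not of the form $iw$ with $w\in S$.

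An algebra $\fB$ of clopen subsets of $G$ is \emph{admissible} if it contains $V$ and the basic sets, is closed under preimages by members of $\Gamma$, and $\Delta\chi_A$ is finitely supported for all $A\in\fB$. Such an algebra is closed under images as well, since
\[s_i[A]=[i]\cap\sigma^{-1}[A],\qquad \sigma[A]=s_0^{-1}[A]\cup s_1^{-1}[A].\]
So every $\vf\in\Gamma$ induces a local homeomorphism $\widehat\vf$ of $\St(\fB)$ with $\widehat\vf\rho=\rho\vf$, where $\rho\colon G\to\St(\fB)$ is the natural surjection.

By \eqref{jumps}, the algebra of all clopen sets $A$ with $\Delta\chi_A$ finitely supported is admissible. It follows that there is a countable admissible algebra. It also follows that if $\fB$ is admissible and $H$ is a clopen set with $\Delta\chi_H=0$, then the algebra $\fB[H]$ generated by $\fB$ and all the sets $\vf^{-1}[H]$, $\vf\in\Gamma$, is admissible.

To an admissible algebra $\fB$ we attach
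\begin{align*}
&\fB^\circ=\{A\in\fB\colon\Delta\chi_A=0\},&&K=\St(\fB^\circ),\\
&Y=\overline{\operatorname{span}}\{\chi_A\colon A\in\fB\}\sub\C(G),&&X=Y\cap\ker\Delta.
\end{align*}
Let $\kappa\colon G\to K$ be the natural surjection. The space $K$ is separable and zero-dimensional. It has no isolated points, because $\fB^\circ$ contains the basic sets.

\begin{lemma}\label{gluing}
Let $\fB$ be admissible.
\begin{enumerate}[(i)]
\item For each finite $F\sub S$ there is a linear isometry $L_F\colon\ell_\infty(F)\to Y$, whose values are simple functions, such that $\Delta L_Fz=z$ for all $z$. Consequently, $\Delta[Y]=c_0(S)$.
\item $X=\{f\circ\kappa\colon f\in\C(K)\}$, so $X$ may be identified with $\C(K)$.
\item The natural map $\St(\fB)\to K$ is at most two-to-one.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose disjoint basic sets $O_w\supseteq\pi^{-1}(s_wc)$, $w\in F$, and put $L_Fz=\sum_{w\in F}z(w)\chi_{V_w\cap O_w}$.

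(ii) Let $f\in X$, and let $g\in Y$ be simple with $\|f-g\|<\eps$. If $F$ is the support of $\Delta g$, then $g-L_F\Delta g$ is a simple function in $X$ within $3\eps$ of $f$. Its level sets belong to $\fB^\circ$. The other inclusion is clear.

(iii) The symmetric difference of any $A\in\fB$ with finitely many suitable sets $V_w$ lies in $\fB^\circ$. So $\fB$ is generated by $\fB^\circ$ and the sets $V_w$. A fiber of $\kappa$ is contained in a fiber of $\pi$, and hence is split by at most one $V_w$.
\end{proof}

For $B\in\fB^\circ$ and $y\in2^\omega$ define words $u_0=\emptyset$ and $u_{n+1}=0\,y(n)\,u_n$, and put
\[B^y_n=s_{u_n10}[B],\qquad B^y=\overline{\textstyle\bigcup_nB^y_n}.\]
The sets $s_{u10}[B]$, where $u$ runs over all concatenations of the blocks $00$ and $01$, are pairwise disjoint. They belong to $\fB^\circ$ because of the following observation:
\begin{equation}\label{prefix}
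\text{if $v$ ends with $0$, $w\in S$, and $s_wp\in[v]$, then $w=vw'$ with $w'\in S$.}
\end{equation}
Indeed, in this situation $v$ is an initial segment of $w111\ldots$.

\subsection{The Boolean algebras.}

A set $A$ \emph{separates} a pair $(E,F)$ of subsets of $G$ if $E\sub A$ and $F\cap A=\emptyset$. For an admissible algebra $\fB$ put
\[m_\fB(E,F)=\overline{\rho[E]}\cap\overline{\rho[F]}\sub\St(\fB).\]
This set meets $B\in\fB$ if and only if the \emph{trace} $(E\cap B,F\cap B)$ is not separated by any member of $\fB$. A function $g\in\C(G)$ is \emph{$\fB$-tame} if $m_\fB(\{g\le a\},\{g\ge b\})$ is scattered whenever $a<b$.

For disjoint clopen sets $(A_n)$ and $M\sub\omega$ we write $A_M=\overline{\bigcup_{n\in M}A_n}$, which is a clopen set. We say that a sequence of points $(x_n)$ \emph{escapes} $(A_n)$ if for every $\vf\in\Gamma$ there is $k$ such that $\vf x_n\notin A_m$ for all $n,m\ge k$.

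\begin{prop}\label{construction}
There are $2^\con$ admissible algebras $\fB$ with the following properties.
\begin{enumerate}
\item[(P1)] For every $B\in\fB^\circ$ there is $y\in2^\omega$ such that $B^y\in\fB^\circ$ and $D\cap B^y\sub\bigcup_nB^y_n$.
\item[(P2)] Let $(A_n)$ be a disjoint sequence in $\fB^\circ$. Let $(x_n)$ be a sequence in $D$ which escapes $(A_n)$ and for which the points $\pi(x_n)$ are distinct. Then there is $M\sub\omega$ such that $A_M\in\fB^\circ$ and no member of $\fB$ separates $(\{x_n\colon n\in M\},\{x_n\colon n\notin M\})$.
\item[(P3)] Every $\fB$-tame function $g\in\C(G)$ with $\Delta g=0$ belongs to $X$.
\end{enumerate}
\end{prop}

The algebras will be built from approximations. A \emph{condition} is a pair $(\fB,\cP)$, where $\fB$ is an admissible algebra and $\cP$ is a family of pairs of subsets of $G$, such that:
\begin{itemize}
\item $|\fB|<\con$ and $|\cP|<\con$;
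\item no member of $\fB$ separates a member of $\cP$;
\item for each member of $\cP$ there is $B\in\fB$ such that its traces on $B$ and on $G\sm B$ both belong to $\cP$.
\end{itemize}

A \emph{dyadic system} is a family $(B_u)_{u\in2^{<\omega}}$ of clopen sets such that $B_\emptyset=G$ and each $B_u$ is the disjoint union of $B_{u0}$ and $B_{u1}$. A closed subset of $\St(\fB)$ is non-scattered if and only if it meets all members of some dyadic system in $\fB$. Hence the last two requirements imply that
\begin{equation}\label{perfect}
m_\fB(E,F)\text{ is not scattered for any }(E,F)\in\cP.
\end{equation}
Conversely, if $m_\fB(E,F)$ is not scattered, then adding to $\cP$ the traces of $(E,F)$ on a suitable dyadic system gives a condition again.

By a \emph{term} we mean a Boolean expression $\tau(H)$ in finitely many members of $\fB$ and finitely many sets $\vf_1^{-1}[H],\ldots,\vf_r^{-1}[H]$, where $\vf_i\in\Gamma$ and $H$ is a variable. There are $|\fB|$ terms, and their values at $H$ form $\fB[H]$. In the next three lemmas $(\fB,\cP)$ is a condition.

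\begin{lemma}\label{suprema}
Let $(A_n)$ be a disjoint sequence in $\fB^\circ$ and let $\cM$ be an almost disjoint family of infinite subsets of $\omega$. Then, for all but fewer than $\con$ sets $M\in\cM$, we have $D\cap A_M\sub\bigcup_{n\in M}A_n$, $\Delta\chi_{A_M}=0$, and $(\fB[A_M],\cP)$ is a condition.
\end{lemma}

\begin{proof}
Since $A_M\cap A_{M'}=A_{M\cap M'}$, the sets $A_M\sm\bigcup_{n\in M}A_n$, $M\in\cM$, are pairwise disjoint. Only countably many of them meet $D$, and for the remaining $M$ we have $\Delta\chi_{A_M}=0$.

Fix $(E,F)\in\cP$ and a term $\tau$ involving $\vf_1,\ldots,\vf_r$. It suffices to show that $\tau(A_M)$ separates $(E,F)$ for at most $2r$ sets $M\in\cM$. Suppose that it does so for distinct $M_0,\ldots,M_{2r}$. Choose $k\in\omega$ such that the sets $M_j\sm k$ are disjoint, and let $H_j=A_{M_j\cap k}\in\fB$. The sets $A_{M_j}\sm H_j$ are disjoint. So, for each $x\in G$, at most $r$ of them contain one of the points $\vf_ix$. For the other indices $j$ we have $x\in\tau(A_{M_j})$ if and only if $x\in\tau(H_j)$.

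Thus a point of $E$ belongs to at least $r+1$ of the sets $\tau(H_j)$, and a point of $F$ to at most $r$ of them. The set of points belonging to at least $r+1$ of them is a member of $\fB$ separating $(E,F)$, which is a contradiction.
\end{proof}

\begin{lemma}\label{promise}
Let $(A_n)$ be a disjoint sequence in $\fB^\circ$, let $x_n\in D$, and let $(B_u)$ be a dyadic system in $\fB$ such that each set $N_u=\{n\colon x_n\in B_u\}$ is infinite. For $M\sub\omega$ let $\cP_M$ consist of $\cP$ and the traces of $(\{x_n\colon n\in M\},\{x_n\colon n\notin M\})$ on all the sets $B_u$.

Then there is $M$ such that $\Delta\chi_{A_M}=0$ and both $(\fB[A_M],\cP)$ and $(\fB,\cP_M)$ are conditions. If $(x_n)$ escapes $(A_n)$, then $(\fB[A_M],\cP_M)$ is a condition too.
\end{lemma}

\begin{proof}
Enumerate the sets $N_u$ in a sequence and choose disjoint finite sets $I_k\sub\omega$ such that $I_k$ meets the first $k+1$ of them. Taking unions of the sets $I_k$ over the members of an almost disjoint family, we get an almost disjoint family $\cM$ of size $\con$ whose members have infinite intersection with every $N_u$.

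For given $u$ and $A\in\fB$, at most one $M\in\cM$ is such that $M\cap N_u$ differs from $\{n\in N_u\colon x_n\in A\}$ by a finite set. Choose $M\in\cM$ for which this happens for no $u$ and $A$, and which satisfies the conclusion of Lemma \ref{suprema}. The first assertion follows.

Assume that $(x_n)$ escapes $(A_n)$ and let $\tau$ be a term involving $\vf_1,\ldots,\vf_r$. The points $\vf_ix_n$ belong to $D$, so there is $k$ such that $\vf_ix_n\notin A_{M\sm k}$ for all $i\le r$ and $n\ge k$. Hence $\tau(A_M)$ and $\tau(A_{M\cap k})\in\fB$ contain the same points $x_n$ with $n\ge k$. By the choice of $M$, the set $\tau(A_M)$ separates none of the new pairs.
\end{proof}

\begin{lemma}\label{levels}
Let $g\in\C(G)$ be $\fB$-tame with $\Delta g=0$, and put $H_a=\overline{\{g>a\}}$. Then, for all but fewer than $\con$ reals $a$, we have $\Delta\chi_{H_a}=0$ and $(\fB[H_a],\cP)$ is a condition.
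\end{lemma}

\begin{proof}
If $a\notin g[D]$, then $\Delta\chi_{H_a}=0$. Fix $(E,F)\in\cP$, a term $\tau$ involving $\vf_1,\ldots,\vf_r$, and reals $a_0<\ldots<a_r$. It suffices to show that some $\tau(H_{a_j})$ does not separate $(E,F)$.

The set
\[\bigcup_{i=1}^r\ \bigcup_{j<r}\ \widehat\vf_i^{\,-1}\big[m_\fB(\{g\le a_j\},\{g\ge a_{j+1}\})\big]\]
is a finite union of closed scattered sets, so it is scattered. By \eqref{perfect} it omits some $z\in m_\fB(E,F)$. Choose a neighborhood $A\in\fB$ of $z$ so small that it is not split by any of the members of $\fB$ occurring in $\tau$, and that no $\vf_i[A]$ meets both $\{g\le a_j\}$ and $\{g\ge a_{j+1}\}$ for any $j<r$.

Then each $\vf_i[A]$ is split by at most one of the sets $H_{a_0},\ldots,H_{a_r}$. So some $H_{a_j}$ splits none of them, and $\tau(H_{a_j})$ either contains $A$ or is disjoint from it. As $A$ meets both $E$ and $F$, this set does not separate $(E,F)$.
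\end{proof}

\begin{proof}[Proof of Proposition \ref{construction}]
Consider the following tasks, each of which extends a given condition $(\fB,\cP)$.
\begin{enumerate}[(a)]
\item For a disjoint sequence $(A_n)$ in $\fB^\circ$, add $A_M$ for some infinite $M$ provided by Lemma \ref{suprema}.
\item For $B\in\fB^\circ$, add a set $B^y$ as in (P1). Here Lemma \ref{suprema} is applied to the countable disjoint family of the sets $s_{u10}[B]$. The index sets $\{u_n\colon n\in\omega\}$ obtained from different $y$ are almost disjoint.
\item For $(A_n)$, $(x_n)$, $(B_u)$ as in Lemma \ref{promise}, with $(x_n)$ escaping $(A_n)$, pass to $(\fB[A_M],\cP_M)$.
\item Let $g\in\C(G)$ satisfy $\Delta g=0$ and let $I$ be a non-empty open interval. If $g$ is $\fB$-tame, add $H_a$ for some $a\in I$ provided by Lemma \ref{levels}. Otherwise, add to $\cP$ a pair $(\{g\le a\},\{g\ge b\})$ witnessing the failure of tameness, together with its traces on a suitable dyadic system.
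\end{enumerate}
Since $|\C(G)|=\con$, there are $\con$ possible sets of data for these tasks. List them in a sequence of length $\con$ in which each occurs cofinally often.

Fix also disjoint basic sets $O_n$ and points $d_n\in O_n\cap D$ such that every $[u]$ contains infinitely many $d_n$. For instance, one may take $O_n=t_{n+1}^{-1}(2^n)$. For any condition, Lemma \ref{promise} applied to $(O_n)$, $(d_n)$, and $([u])$ gives two extensions, $(\fB[O_M],\cP)$ and $(\fB,\cP_M)$. The set $O_M$ added in the first one separates a pair added in the second.

For $\eta\in2^\con$ define an increasing chain of conditions $(\fB_\alpha,\cP_\alpha)$, $\alpha<\con$, as follows. Start from a fixed countable admissible algebra and the empty family, and take unions at limit stages. At stage $\alpha$, perform the $\alpha$-th task if the clopen sets in its data belong to $\fB_\alpha$. Then pass to the first or the second of the above two extensions, according to the value of $\eta(\alpha)$. All choices are made by means of fixed well-orderings. We have $|\fB_\alpha|+|\cP_\alpha|\le|\alpha|+\omega<\con$, so the recursion can be carried out.

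Let $\fB$ and $\cP$ be the unions of the chain. They satisfy all the requirements on a condition except the bound on cardinality, so \eqref{perfect} holds for them. If $\eta$ and $\eta'$ first differ at $\alpha$, then the set $O_M$ considered at that stage belongs to exactly one of the two resulting algebras. Hence we obtain $2^\con$ distinct algebras.

As $\con$ has uncountable cofinality, every task whose sets lie in $\fB$ has been performed. This gives (P1).

Let $(A_n)$ and $(x_n)$ be as in (P2). Every subsequence of $(x_n)$ has a further subsequence whose terms have pairwise disjoint basic neighborhoods. Task (a), applied to every second one of these neighborhoods, yields a member of $\fB$ which contains infinitely many terms of the subsequence and omits infinitely many. Repeating this, we get a dyadic system in $\fB$ each member of which contains infinitely many $x_n$. Now task (c) gives (P2).

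Finally, let $g$ be as in (P3). By \eqref{perfect}, the second alternative in (d) never occurred for $g$. So $H_a\in\fB^\circ$ for a dense set of reals $a$, and hence $g\in X$.
\end{proof}

\subsection{Operators on $\C(K)$.}

From now on $\fB$ is an algebra as in Proposition \ref{construction}, and $X=\C(K)$ and $Y$ are the spaces attached to it.

For $\vf\in\Gamma$ let $C_\vf\in\cL(Y)$ be given by $C_\vf f=f\circ\vf$. We identify $h\in Y$ with the operator of multiplication by $h$. Put
\[\A_n=\Big\{\sum_{\vf\in\Gamma_n}h_\vf C_\vf\colon h_\vf\in Y\Big\},\qquad \A=\overline{\textstyle\bigcup_n\A_n}\sub\cL(Y).\]
The properties of the sets $\Gamma_n$ noted above show that $\A_n\sub\A_{n+1}$ and $\A_n\A_m\sub\A_{n+m}$, that $\A$ contains every $C_\vf$, and that
\[\Big\|\sum_{\vf\in\Gamma_n}h_\vf C_\vf\Big\|=\Big\|\sum_{\vf\in\Gamma_n}|h_\vf|\Big\|_\infty.\]
Members of $\bigcup_n\A_n$ whose coefficients $h_\vf$ are simple functions will be called \emph{elementary}. They are dense in the unital Banach algebra $\A$.

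\begin{lemma}\label{algebra}
\begin{enumerate}[(i)]
\item If $\vf\in\Gamma$ is injective on $A\in\fB$, then $\chi_A\sim\chi_{\vf[A]}$ in $\A$. In particular, $1\sim1\oplus1$.
\item $\beta(a|X)=\|a\|$ for every $a\in\A$.
\item For every non-zero $a\in\A$ there are $b,b'\in\A$ with $bab'=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $R_{\vf,A}f$ be equal to $f\circ(\vf|A)^{-1}$ on $\vf[A]$ and to $0$ elsewhere. If $\vf=s_v\sigma^k$ and $|u|=k$, then $(\vf|A)^{-1}$ agrees with $s_u\sigma^{|v|}$ on $\vf[A\cap[u]]$. Hence $R_{\vf,A}\in\A$. The two products of $R_{\vf,A}$ and $\chi_AC_\vf$ are $\chi_A$ and $\chi_{\vf[A]}$. For the last claim, write $1=\chi_{[0]}+\chi_{[1]}$.

(ii) We may assume that $a\in\A_n$ is elementary. There is an $n$-small set $O$ on which the coefficients of $a$ take constant values $c_\vf$ with $\sum_\vf|c_\vf|=\|a\|$. Put
\[R=\sum_{\vf\in\Gamma_n}\sgn(c_\vf)R_{\vf,O}.\]
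Then $\|R\|\le1$, $R=R\chi_O$, and $\chi_OaR=\|a\|\chi_O$. Let $O_k\sub O$ be disjoint non-empty basic sets. The functions $R\chi_{O_k}$ lie in the unit ball of $X$ and are supported by disjoint basic sets. They show that $\beta(a|X)\ge\|a\|$.

(iii) Choose an elementary $a'$ with $\|a-a'\|<\|a'\|$, and take $O$ and $R$ for $a'$ as in (ii). By the Neumann series, $\chi_OaR$ is invertible in $\chi_O\A\chi_O$. So it suffices to find $O'\sub O$ with $\chi_{O'}\sim1$.

The set $O$ contains some $[u]\cap t_N^{-1}(j)$. Choose pairwise incomparable words $v_k$, $k\in\zet/2^N\zet$, which extend $u$ and satisfy $k+|v_k|\equiv j\pmod{2^N}$. The sets $s_{v_k}[t_N^{-1}(k)]$ are disjoint subsets of $O$, and by (i) their union is as required.
\end{proof}

Fix $T\in\cL(X)$. For $x\in G$ let $\mu_x$ be the measure on $K$ given by $\mu_x(f)=Tf(x)$. Let $\lambda$ be a finite positive Radon measure on $K$ such that $\mu_x\ll\lambda$ for all $x\in D$. The next lemma says that, on small sets, $\mu_x$ is nearly concentrated on a finite part of the orbit of $x$.

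\begin{lemma}\label{local}
For every $\eps>0$ there is $\delta>0$ such that, for all sufficiently large $n$,
\[|\mu_x|\big(A\sm\kappa[\Gamma_nx]\big)\le2\eps\]
whenever $x\in G$, $A\in\fB^\circ$, and $\lambda(A)<\delta$.
\end{lemma}

\begin{proof}
By regularity it is enough to find $n$ and $\delta$ such that $|\mu_x(A)|\le\eps$ whenever $A\in\fB^\circ$, $\lambda(A)<\delta$, and $A\cap\Gamma_nx=\emptyset$. Suppose that there are none. Then we have $A_n\in\fB^\circ$ and $x_n\in G$, $n\ge1$, with
\[\lambda(A_n)<1/n,\qquad A_n\cap\Gamma_nx_n=\emptyset,\qquad |T\chi_{A_n}(x_n)|>\eps.\]
These are open conditions on $x_n$. So we may assume that $x_n\in D$ and that the points $\pi(x_n)$ are distinct. Write $\mu_n=\mu_{x_n}$.

We first make the sets $A_n$ disjoint. Let $\nu$ be a $weak^\ast$ cluster point of $(|\mu_n|)$ and let $\nu_s$ be its singular part with respect to $\lambda$. Since $\mu_n\perp\nu_s$, we can shrink $A_n$ within $\fB^\circ$ so that $\nu_s(A_n)<1/n$ and still $|\mu_n(A_n)|>\eps$. Then $\nu(A_n)\to0$. Choose inductively $n_1<n_2<\ldots$ with
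\[\nu(A_{n_j})<\eps2^{-j-1}\quad\text{and}\quad|\mu_{n_j}|\Big(\bigcup_{i<j}A_{n_i}\Big)<\eps/2.\]
This is possible because the union is a clopen set of $\nu$-measure less than $\eps/2$. Remove this union from $A_{n_j}$ and renumber. Now the sets $A_n$ are disjoint, $|\mu_n(A_n)|>\eps/2$, and still $A_n\cap\Gamma_nx_n=\emptyset$.

By Rosenthal's lemma we may also assume that $\sum_{m\ne n}|\mu_n|(A_m)<\eps/8$ for all $n$. For a fixed $\vf\in\Gamma$, the same lemma applied to the Dirac measures at the points $\vf x_n$ gives a subsequence along which $\vf x_n\notin A_m$ for $m\ne n$. Moreover, $\vf x_n\in\Gamma_nx_n$ for large $n$, and then $\vf x_n\notin A_n$. After diagonalizing over $\Gamma$, we may therefore assume that $(x_n)$ escapes $(A_n)$.

Take an uncountable almost disjoint family of infinite sets $N\sub\omega$. For each of them, apply (P2) to the subsequences indexed by $N$, obtaining a set $M=M(N)\sub N$. The closed sets $A_M\sm\bigcup_{n\in M}A_n$, now formed in $K$, are pairwise disjoint, so one of them is $\lambda$-null. For the corresponding $N$ and $M$ we have $T\chi_{A_M}(x_n)=\sum_{m\in M}\mu_n(A_m)$ for all $n$. Hence
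\[|T\chi_{A_M}(x_n)|>3\eps/8\quad(n\in M),\qquad |T\chi_{A_M}(x_n)|<\eps/8\quad(n\in N\sm M).\]
As $T\chi_{A_M}\in X$, some member of $\fB$ separates $\{x_n\colon n\in M\}$ from $\{x_n\colon n\in N\sm M\}$. This contradicts (P2).
\end{proof}

For $\vf\in\Gamma$ and $x\in G$ put $g_\vf(x)=\mu_x(\{\kappa(\vf x)\})$.

\begin{lemma}\label{coefficients}
For every $\vf\in\Gamma$ there is $h_\vf\in Y$ which agrees with $g_\vf$ outside countably many fibers of $\pi$.
\end{lemma}

\begin{proof}
For $\eps>0$ let $\delta$ be as in Lemma \ref{local}, and let
\[E_\eps=\{x\in G\colon\lambda(\{\kappa(\vf x)\})\ge\delta\}.\]
Only finitely many points of $K$ have measure at least $\delta$, and $\widehat\vf$ is finite-to-one. By Lemma \ref{gluing}(iii), $\rho[E_\eps]$ is finite. Hence so is $\pi[E_\eps]$.

Let $x_0\notin E_\eps$. Take a large $n$ and an $n$-small neighborhood $O$ of $x_0$. Choose $A\in\fB^\circ$ with $\vf x_0\in A\sub\vf[O]$ and $\lambda(A)<\delta$. For $x$ in the neighborhood $W=O\cap\vf^{-1}[A]\in\fB$ of $x_0$ we have $A\cap\Gamma_nx=\{\vf x\}$. Therefore Lemma \ref{local} gives
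\begin{equation}\label{approx}
|g_\vf-T\chi_A|\le2\eps\quad\text{on }W.
\end{equation}
It follows that $g_\vf$ is continuous at each point outside $\bigcup_jE_{1/j}$. This union is covered by countably many fibers of $\pi$. The fibers are nowhere dense, so the complement of the union is dense. Let $h_\vf\in\C(G)$ agree with $g_\vf$ on this complement. By density, \eqref{approx} holds for $h_\vf$ as well.

The set $W$ contains the fiber of $\rho$ through $x_0$, and $T\chi_A$ is constant on that fiber. Thus the oscillation of $h_\vf$ exceeds $4\eps$ on only finitely many fibers of $\rho$. The same is true of $h_\vf-f$ for any $f\in Y$. As $\eps$ is arbitrary, all these functions are $\fB$-tame.

For all but finitely many $w\in S$ we have $s_wp\notin E_\eps$ and $\vf s_w=s_{w'}$ for some $w'\in S$. Apply the above to $x_0=s_wp$ for such a $w$. Since $O$ is basic and $A\in\fB^\circ$, the point $s_wq$ also belongs to $W$. Since $\Delta T\chi_A=0$, we obtain $|\Delta h_\vf(w)|\le4\eps$. Hence $\Delta h_\vf\in c_0(S)$.

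By Lemma \ref{gluing}(i) there is $f\in Y$ with $\Delta f=\Delta h_\vf$. Now (P3) yields $h_\vf-f\in X$, and so $h_\vf\in Y$.
\end{proof}

\begin{prop}\label{operators}
For every $T\in\cL(X)$ there is a unique $\Phi(T)\in\A$ such that $T-\Phi(T)|X\colon X\to Y$ is weakly compact. The map $\Phi\colon\cL(X)\to\A$ is a surjective unital homomorphism, and its kernel is the ideal of weakly compact operators.
\end{prop}

\begin{proof}
Let $a_n=\sum_{\vf\in\Gamma_n}h_\vf C_\vf$, with $h_\vf$ from Lemma \ref{coefficients}. Take $\eps,\delta,n$ as in Lemma \ref{local}. If $f\in X$, $\|f\|\le1$, is supported by a set $A\in\fB^\circ$ with $\lambda(A)<\delta$, then
\[\Big|Tf(x)-\sum_{\vf\in\Gamma_n}g_\vf(x)f(\vf x)\Big|\le2\eps\qquad(x\in G),\]
because the points $\kappa(\vf x)$, $\vf\in\Gamma_n$, are distinct. The sum equals $a_nf(x)$ on a dense set, so $\|Tf-a_nf\|\le2\eps$. Since $\lambda(A_k)\to0$ for every disjoint sequence $(A_k)$, we get $\beta(T-a_n|X)\le2\eps$.

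Thus $\beta(T-a_n|X)\to0$. By Lemma \ref{algebra}(ii), the sequence $(a_n)$ is Cauchy, and its limit $\Phi(T)$ is the only $a\in\A$ with $\beta(T-a|X)=0$. Clearly $\Phi$ is linear and unital, and $\|\Phi(T)\|=\beta(T)$, which identifies the kernel. It is multiplicative because
\[TT'-aa'|X=(T-a|X)T'+a(T'-a'|X).\]

Let $a\in\A$ be elementary. By \eqref{jumps} and admissibility, there is a finite $F\sub S$ which supports $\Delta af$ for all $f\in X$. The formula $Tf=af-L_F\Delta af$ defines $T\in\cL(X)$ with $\Phi(T)=a$ and $\|T\|\le3\|a\|$. Every member of $\A$ is the sum of an absolutely convergent series of elementary ones, so $\Phi$ is onto.
\end{proof}

\subsection{Idempotents and hyperplanes.}

We begin with two consequences of (P1).

\begin{lemma}\label{swindle}
\begin{enumerate}[(i)]
\item $[\chi_A]=0$ in $K_0(\A)$ for every $A\in\fB$.
\item $X\simeq X\oplus X$ and $X\simeq X\oplus\er$.
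\end{enumerate}
\end{lemma}

\begin{proof}
Let $B\in\fB^\circ$, take $y$ as in (P1), and write $C=B^y$ and $C'=C\sm B^y_0$. The set $C'$ is the disjoint union of $C\cap[00]$ and $C\cap[01]$. The map $\sigma^2$ takes $C\cap[0i]$ homeomorphically onto the closure of $\bigcup_{y(n)=i}B^y_n$. These two closures partition $C$. Hence $\sigma^2$ maps $C'$ bijectively onto $C$.

(i) By Lemma \ref{algebra}(i), $[\chi_C]=[\chi_{C'}]+[\chi_{B^y_0}]=[\chi_C]+[\chi_B]$. So $[\chi_B]=0$ for all $B\in\fB^\circ$. As $V\in\fB^\circ$, we also get $[\chi_{V_w}]=[\chi_V]=0$. For arbitrary $A\in\fB$, the function $\chi_A-\sum_w\Delta\chi_A(w)\chi_{V_w}$ is an integer-valued member of $X$. It is therefore an integer combination of characteristic functions of members of $\fB^\circ$. The claim follows from the finite additivity of $A\mapsto[\chi_A]$.

(ii) Take $B=G$. Composition with $\sigma^2$ identifies $\chi_CY$ with $\chi_{C'}Y$, and it identifies $Y$ with $\chi_{[10]}Y$. By (P1) and \eqref{prefix}, the pairs $\{s_wp,s_wq\}$, $w\in S$, which meet $C$ are exactly those with $w=u_n10w'$, where $n\in\omega$ and $w'\in S$. Hence both identifications preserve the condition $\Delta f=0$ in both directions. We obtain
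\[\chi_CX=\chi_{C'}X\oplus\chi_{[10]}X\simeq\chi_CX\oplus X.\]
Adding $\chi_{G\sm C}X$ to both sides gives $X\simeq X\oplus X$.

On the other hand, $f\mapsto(f\circ s_0,f\circ s_1)$ is an isomorphism of $Y$ onto $Y\oplus Y$. By \eqref{jumps} and the sentence following it, this isomorphism maps $X$ onto $X\oplus X'$, where $X'=\{f\in X\colon f(p)=f(q)\}$. As $\chi_V\in X\sm X'$, the space $X'$ is a hyperplane of $X$. Therefore
\[X\oplus\er\simeq X\oplus X'\oplus\er\simeq X\oplus X\simeq X.\qedhere\]
\end{proof}

To pass from characteristic functions to arbitrary idempotents we use matrix subalgebras of $\A$. Consider an \emph{arc} $I=\{j,j+1,\ldots,j+l\}\sub\zet/2^N\zet$, where $l<2^N$, and write $\chi_I$ for the characteristic function of $t_N^{-1}[I]$. Let $m\in\omega$ and $H=t_N^{-1}(j-m)$. The sets $s_v[H]$ with $m\le|v|\le m+l$ partition $t_N^{-1}[I]$. Their number $d$ depends only on $l$ and $m$.

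Let $\A(I,m)$ consist of the operators $a=\chi_Ia\chi_I$ on $Y$ of the form
\[af(s_vz)=\sum_{v'}h_{vv'}(z)f(s_{v'}z)\qquad(z\in H),\]
where $m\le|v|,|v'|\le m+l$ and $h_{vv'}\in\chi_HY$. This algebra is isometric to $M_d(\chi_HY)$ with the maximal row sum norm. We have
\begin{equation}\label{sandwich}
\chi_I\A_m\chi_I\sub\A(I,m)\sub\A_{m+l}\qquad\text{whenever }l+m<2^N.
\end{equation}
The second inclusion holds because $s_{v'}z=s_{v'}\sigma^{|v|}(s_vz)$. For the first one, let $\vf\in\Gamma_m$ and $m\le|v|\le m+l$. Then $\vf s_v=s_{v'}$ with $-m\le|v'|-m\le l+m$. If $s_{v'}[H]$ meets $t_N^{-1}[I]$, then $|v'|-m$ is congruent modulo $2^N$ to one of $0,\ldots,l$. Since $l+m<2^N$, this forces $m\le|v'|\le m+l$.

The group $K_0(\A(I,m))$ is generated by classes of characteristic functions of members of $\fB$. By Lemma \ref{swindle}(i),
\begin{equation}\label{zero}
\text{the map }K_0(\A(I,m))\to K_0(\A)\text{ is zero.}
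\end{equation}

\begin{prop}\label{kzero}
$K_0(\A)=0$.
\end{prop}

\begin{proof}
We work in $Q=\ell_\infty(\A)/c_0(\A)$. Arcs in the $N$-th coordinate are taken in $\zet/2^N\zet$, and finitely many coordinates may always be ignored. Let $\cS_n$ consist of the classes of bounded sequences in $\A_n$, and let $\cS$ be the closure of $\bigcup_n\cS_n$. This is a unital Banach algebra containing all constant sequences.

Let $e_1\in\cS$ be given by the characteristic functions of the arcs $\{0,\ldots,2^{N-1}-1\}$, and put $e_2=1-e_1$. Let $r_k\in\cS$ be given in the same way by the sets of residues at distance at most $k$ from $\{0,2^{N-1}\}$. A member of $\Gamma_n$ changes $t_N$ by at most $n$. So, for $a\in\cS_n$ and $i\ne j$,
\[ar_k=r_{k+n}ar_k,\qquad r_ka=r_kar_{k+n},\qquad e_iae_j=r_ne_iae_jr_n.\]
Hence $\cJ=\overline{\bigcup_kr_k\cS_kr_k}$ is an ideal of $\cS$, and
\begin{equation}\label{split}
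\cS/\cJ\cong(e_1\cS e_1/e_1\cJ e_1)\oplus(e_2\cS e_2/e_2\cJ e_2).
\end{equation}

Fix $i\in\{1,2\}$ and $k\ge1$. For large $N$, the $N$-th coordinate of $e_ir_k$ corresponds to two arcs $I_N,I_N'$. Their sizes are independent of $N$ and at most $k+1$, and their distance tends to infinity. Put $\cJ_{i,k}=Q\big(\A(I_N,k)\oplus\A(I_N',k)\big)$. By \eqref{sandwich},
\[e_ir_k\cS_kr_ke_i\ \sub\ \cJ_{i,k}\ \sub\ e_ir_{2k}\cS_{2k}r_{2k}e_i.\]
So the algebras $\cJ_{i,k}$, $k=1,2,4,\ldots$, increase and have dense union in $e_i\cJ e_i$.

Each $\cJ_{i,k}$ is a direct sum of two matrix algebras of fixed size. The entries of each summand lie in an algebra of bounded sequences $(h_N)$, $h_N\in\chi_{H_N}Y$, taken modulo null sequences. Such an algebra is of the form $\C(L)$. It is the closed span of its idempotents, so $L$ is zero-dimensional.

By Lemma \ref{lifting}, the map $K_0(e_i\cS e_i)\to K_0(e_i\cS e_i/e_i\cJ e_i)$ is therefore onto. By \eqref{split} and exactness, $K_0(\cS)$ is generated by the images of $K_0(e_1\cS e_1)$, $K_0(e_2\cS e_2)$, and $K_0(\cJ)$.

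Let $I^i_N$ be the arc defining $e_i$, enlarged by $2^{N-3}$ residues at each end, and let $Q_i=Q(\A(I_N^i,N))$. For fixed $n$ and large $N$ we have $\A_n\sub\A_N$, and \eqref{sandwich} applies to $I^i_N$ with $m=N$. Since $Q_i$ is closed, it follows that $e_i\cS e_i\sub Q_i$ and $\cJ\sub Q_1$. By \eqref{zero} and Lemma \ref{evaluation}, $\ev$ vanishes on the images of the three groups above. Hence it vanishes on the image of $K_0(\cS)$. Applying this to a constant sequence, we get $[e]=0$ for every idempotent matrix $e$ over $\A$.
\end{proof}

The following deduction is the argument of Cuntz \cite{Cu81}.

\begin{cor}\label{equivalent}
Every non-zero idempotent $e\in\A$ is equivalent to $1$.
\end{cor}

\begin{proof}
By Lemma \ref{algebra}(iii), $beb'=1$ for some $b,b'\in\A$. Then $e'=eb'be$ is an idempotent in $e\A e$ equivalent to $1$, so $e\sim1\oplus(e-e')$. As $1\sim1\oplus1$, we have $e\sim e\oplus1_k$ and $1_k\sim1$ for all $k\ge1$. By Proposition \ref{kzero}, $e\oplus1_k\sim1_k$ for some $k$.
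\end{proof}

\subsection{The final step.}

All closed subspaces of $X$ of a given finite codimension are mutually isomorphic. By Lemma \ref{swindle}(ii), they are isomorphic to $X$. Consequently, every Banach space which admits a Fredholm operator into $X$ is isomorphic to $X$.

Let $P\in\cL(X)$ be a projection of infinite rank. It is not weakly compact, so $\Phi(P)$ is a non-zero idempotent. By Corollary \ref{equivalent} and the surjectivity of $\Phi$, there are $U,U'\in\cL(X)$ with
\[\Phi(UU')=1,\qquad\Phi(U'U)=\Phi(P).\]
Then $UPU'-I$ and $PU'UP-P$ are weakly compact. Thus both compositions of $U|P[X]\colon P[X]\to X$ and $PU'\colon X\to P[X]$ are weakly compact perturbations of the identity, and hence are Fredholm. It follows that $U|P[X]$ is Fredholm and $P[X]\simeq X$. So $X=\C(K)$ is prime. It is isomorphic to its square by Lemma \ref{swindle}(ii).

If $T\in\cL(X)$ is not weakly compact, then Lemma \ref{algebra}(iii) gives $U,U'\in\cL(X)$ with $\Phi(UTU')=1$. The operator $UTU'$ is Fredholm, so the identity of some closed subspace of finite codimension factors through $T$. That subspace is isomorphic to $X$.

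It remains to count the isomorphism classes. We write $X_\fB$, $Y_\fB$, $\A_\fB$ to show the dependence on the algebra $\fB$ from Proposition \ref{construction}. Fix one such algebra $\fB_*$. For each $\fB$ with $X_\fB\simeq X_{\fB_*}$, Proposition \ref{operators} gives an algebra isomorphism $\theta_\fB\colon\A_\fB\to\A_{\fB_*}$.

We claim that $\fB$ is determined by the values $\theta_\fB(\chi_O)$, with $O$ basic. Suppose that $\fB$ and $\fB'$ give the same values. Let $A\in\fB$ and put $a=\theta_{\fB'}^{-1}\theta_\fB(\chi_A)$. Then $\chi_Oa=\chi_O$ for basic $O\sub A$, and $\chi_Oa=0$ for basic $O$ disjoint from $A$. Hence the function $a(\chi_G)\in Y_{\fB'}$ agrees with $\chi_A$ on a dense set, and so $A\in\fB'$. By symmetry, $\fB=\fB'$.

There are countably many basic sets and $|\A_{\fB_*}|=\con$. So each isomorphism class contains $X_\fB$ for at most $\con$ algebras $\fB$. The $2^\con$ algebras therefore give $2^\con$ classes. Choosing one space from each class, and leaving out the classes of $c_0$ and $\ell_\infty$ should they occur, completes the proof of Theorem \ref{main}.\qed

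\section{Further results, remarks, and questions}

\subsection{Operator ideals}

Let $K$ be as in Theorem \ref{main}. By the factorization property, the weakly compact operators form the largest proper ideal of $\cL(\C(K))$. In fact, Proposition \ref{operators} identifies the quotient by this ideal with the simple algebra $\A$, which has cardinality $\con$.

\subsection{Complex scalars}

The corresponding spaces of complex-valued functions are prime as well. Indeed, Proposition \ref{operators} and Lemma \ref{swindle} pass to complexifications. Lemma \ref{algebra}(iii) holds with complex signs in the definition of $R$. Lemma \ref{lifting} holds with $K_1(\mathbb C)=0$ in place of $K_7(\er)=0$. The rest of the proof of primeness is unchanged.

\subsection{Other prime spaces}

Theorem \ref{main} has no metrizable counterpart. Every infinite-dimensional $\C(K)$ contains $c_0$, so by Sobczyk's theorem a separable prime space $\C(K)$ is isomorphic to $c_0$. By the Cembranos--Freniche theorem, the same is true of a prime space $\C(K\times L)$ with $K$ and $L$ infinite. In particular, our method says nothing about separable prime Banach lattices.

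In the other direction, the construction uses a countable family of basic sets, and this bounds the density of the examples by $\con$.

\begin{prob}
Are there prime spaces $\C(K)$ of arbitrarily large density?
\end{prob}

One may also ask for an analogue of the prime space of Gowers and Maurey among spaces of continuous functions.

\begin{prob}
Is there an indecomposable space $\C(K)$ isomorphic to its hyperplanes?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AG11} D.E. Alspach, E.M. Galego, \emph{Geometry of the Banach spaces $C(\beta\mathbb N\times K,X)$ for compact metric spaces $K$}, Studia Math. 207 (2011), 153--180.

\bibitem{Ce84} P. Cembranos, \emph{$C(K,E)$ contains a complemented copy of $c_0$}, Proc. Amer. Math. Soc. 91 (1984), 556--558.

\bibitem{Cu81} J. Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. 113 (1981), 181--197.

\bibitem{DU77} J. Diestel, J.J. Uhl, \emph{Vector Measures}, Mathematical Surveys 15, American Mathematical Society, 1977.

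\bibitem{Fr84} F.J. Freniche, \emph{Barrelledness of the space of vector valued and simple functions}, Math. Ann. 267 (1984), 479--486.

\bibitem{GJ60} L. Gillman, M. Jerison, \emph{Rings of Continuous Functions}, Van Nostrand, 1960.

\bibitem{GK21} M. Gonz\'alez, T. Kania, \emph{Grothendieck spaces: the landscape and perspectives}, Jpn. J. Math. 16 (2021), 247--313.

\bibitem{GM97} W.T. Gowers, B. Maurey, \emph{Banach spaces with small spaces of operators}, Math. Ann. 307 (1997), 543--568.

\bibitem{Ha81} R. Haydon, \emph{A non-reflexive Grothendieck space that does not contain $\ell_\infty$}, Israel J. Math. 40 (1981), 65--73.

\bibitem{HRY93} N. Higson, J. Roe, G. Yu, \emph{A coarse Mayer--Vietoris principle}, Math. Proc. Cambridge Philos. Soc. 114 (1993), 85--97.

\bibitem{JKS16} W.B. Johnson, T. Kania, G. Schechtman, \emph{Closed ideals of operators on and complemented subspaces of Banach spaces of functions with countable support}, Proc. Amer. Math. Soc. 144 (2016), 4471--4485.

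\bibitem{Ka78} M. Karoubi, \emph{$K$-Theory. An Introduction}, Springer, 1978.

\bibitem{Ko04} P. Koszmider, \emph{Banach spaces of continuous functions with few operators}, Math. Ann. 330 (2004), 151--183.

\bibitem{Ko12} P. Koszmider, \emph{A $C(K)$ Banach space which does not have the Schroeder--Bernstein property}, Studia Math. 212 (2012), 95--117.

\bibitem{La99} N.J. Laustsen, \emph{$K$-theory for algebras of operators on Banach spaces}, J. London Math. Soc. 59 (1999), 715--728.

\bibitem{Li67} J. Lindenstrauss, \emph{On complemented subspaces of $m$}, Israel J. Math. 5 (1967), 153--156.

\bibitem{Pe60} A. Pe\l czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. 19 (1960), 209--228.

\bibitem{Pl04} G. Plebanek, \emph{A construction of a Banach space $C(K)$ with few operators}, Topology Appl. 143 (2004), 217--239.

\bibitem{PRS} G. Plebanek, J. Rondo\v s, D. Sobota, \emph{Complemented subspaces of Banach spaces $\C(K\times L)$}, arXiv:2405.19120.

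\bibitem{Pu89} I.F. Putnam, \emph{The $C^*$-algebras associated with minimal homeomorphisms of the Cantor set}, Pacific J. Math. 136 (1989), 329--353.

\bibitem{RS26} J. Rondo\v s, D. Sobota, \emph{Complementability of separable spaces $\C(K)$ in Banach spaces}, arXiv:2603.12922.

\bibitem{Sc08} I. Schlackow, \emph{Centripetal operators and Koszmider spaces}, Topology Appl. 155 (2008), 1227--1236.

\bibitem{Sch93} H. Schr\"oder, \emph{$K$-Theory for Real $C^*$-Algebras and Applications}, Pitman Research Notes in Mathematics 290, Longman, 1993.

\bibitem{Wo66} R. Wood, \emph{Banach algebras and Bott periodicity}, Topology 4 (1966), 371--389.

\end{thebibliography}

\end{document}
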